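# Counterexamples and a sharp threshold for the quaternionic Calabi problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quaternionic Monge–Ampère equation is not always solvable on compact HKT manifolds, in every real dimension $4n\ge 8$. On a family of Hopf manifolds with parameter $\gamma\geq 1$, it is solvable for all smooth data exactly when $\gamma\le 2+\frac1{n-1}$. The same obstruction disproves the conjecture on the maximal existence time of the HKT–Ricci flow. It also gives a strictly pseudoconvex domain on which the Dirichlet problem has no classical solution. In the positive direction, we prove the Alesker–Verbitsky conjecture for all HKT nilmanifolds, and solvability on all compact homogeneous hypercomplex manifolds with an HKT metric.

## 1. Introduction

Let $(M^{4n},I,J,K,g)$ be a compact connected HKT (hyperkähler with torsion) manifold with HKT form $\Omega$. The quaternionic Calabi problem asks whether, for every $F\in C^\infty(M)$, there are $\varphi\in C^\infty(M)$ and $b\in\mathbb R$ with
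$$(\Omega+\partial\partial_J\varphi)^n=e^{F+b}\,\Omega^n,\qquad \Omega+\partial\partial_J\varphi>0. \tag{1}$$
Alesker and Verbitsky [AV2] conjectured that this is so at least when the canonical bundle is holomorphically trivial. That hypothesis has been expected to be unnecessary, as it is for the complex equation on Hermitian manifolds; see [DS, §1 and §2.3]. The general problem is recorded as open in [GV2].

**Previous results.** The $C^0$ estimate always holds (Alesker–Shelukhin [AS], Sroka [Sr]). Solvability for all $F$ was proved by Alesker [A] on flat hyperkähler manifolds, by Dinew–Sroka [DS] on hyperkähler manifolds, and by Gentili–Vezzoni [GV2] on locally conformally hyperkähler manifolds. Gentili–Trusiani–Vezzoni [GTV] obtained continuous weak solutions on locally flat HKT manifolds with trivial canonical bundle. On certain nilmanifolds, smooth solutions were known for torus-invariant data [GV1].

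**New results.** Throughout, $n\ge2$. Write $q=(z,w)\in\mathbb H\times\mathbb H^{n-1}$, and for $\gamma\ge 1$ put
$$A(z,w)=(ez,\,e^{\gamma}w),\qquad M_\gamma=(\mathbb H^n\setminus0)/\langle A\rangle\cong S^{4n-1}\times S^1 .$$
Define a real-analytic function $t$ on $\mathbb H^n\setminus 0$ by
$$e^{-2t}|z|^2+e^{-2\gamma t}|w|^2=1 .$$
Then $t\circ A=t+1$, and $t$ is the potential of an HKT metric $g_\gamma$ on $M_\gamma$ (Lemma 2.2). Set
$$\gamma_*=2+\frac1{n-1}.$$

**Theorem A.** *Equation (1) on $(M_\gamma,g_\gamma)$ is solvable for every smooth $F$ if and only if $\gamma\le\gamma_*$. For $\gamma>\gamma_*$ it has no solution for some real-analytic $F$.*

For example, take $n=2$ and $\gamma=4$. There is no solution for
$$F=-\log\Big(1+\exp\big(k(\tfrac34+e^{-t}\operatorname{Re}z)\big)\Big)$$
when $k$ is large.

The HKT–Ricci flow is $\partial_sg_s=-\mathrm{Ric}^+(g_s)$, where $\mathrm{Ric}^+$ is the $J$-invariant part of the Chern–Ricci tensor. Bedulli–Gentili–Vezzoni [BGV] and Brienza–Streets [BrS] conjectured that it exists as long as the evolving cohomology class contains a metric; see [GV2, Conjecture 1.2]. This is known in real dimension four, and on hyperkähler and locally conformally hyperkähler manifolds [BrS, BGV, GV2].

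**Theorem B.** *This conjecture is false. If $\gamma>5$, the class of $g_\gamma$ contains smooth HKT metrics whose flows have arbitrarily short maximal existence time.*

For the Dirichlet problem, a smooth subsolution guarantees a smooth solution on bounded domains in $\mathbb H^n$ (Zhu [Z]) and in quotients of $\mathbb H^n$ by translations (Ma–Zhu [MZ]). Ma–Zhou–Zhu [MZZ] extended this to $k$-Hessian equations. The principle fails for quotients by linear maps.

**Theorem C.** *There is a flat hypercomplex manifold with holonomy in $SL(n,\mathbb H)$ containing a relatively compact, smooth, strictly pseudoconvex domain $D$ with the following property. For some smooth boundary values and some positive constant right-hand side, the quaternionic Monge–Ampère Dirichlet problem has a smooth strictly plurisubharmonic subsolution, but no plurisubharmonic solution in $C^2(D)\cap C(\overline D)$.*

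Finally, the standard families of HKT manifolds contain no counterexample.

**Theorem D.** *On a compact connected HKT manifold, (1) is solvable for every smooth $F$ in each of the following cases.*

1. *The Obata connection preserves a flag of quaternionic subbundles $0=V_0\subset\dots\subset V_m=TM$ and a hyperhermitian metric on each $V_j/V_{j-1}$.*
2. *The global vector fields preserving $I,J,K$ span every tangent space.*

*Case 1 includes all nilmanifolds with an invariant hypercomplex structure and any HKT metric, so the Alesker–Verbitsky conjecture holds for them. Case 2 includes Joyce's homogeneous manifolds [J], such as $SU(3)$, with any HKT metric.*

The canonical bundle of $M_\gamma$ is not holomorphically trivial. We therefore do not settle the Alesker–Verbitsky conjecture for all manifolds with trivial canonical bundle. Theorem C shows that the obstruction found here is compatible with a trivial canonical bundle on manifolds with boundary.

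All three counterexamples follow from one inequality, proved in Section 3. Sections 4 and 5 apply it. Sections 6 and 7 contain the existence results.

## 2. Preliminaries

The Obata connection $\nabla$ is the torsion-free connection preserving $I,J,K$. The letter $Q$ runs over $\{1,I,J,K\}$. A symmetric bilinear form $B$ is *hyperhermitian* if it is invariant under each $Q$. We write $B[\xi]=B(\xi,\xi)$.

The eigenvalues of $B$ relative to a hyperhermitian metric $g$ come in groups of four. Counting each group once gives $n$ numbers, with sum $\operatorname{tr}_gB$ and product $\det_gB$. On $\mathbb H^n$, the symbol $\det$ refers to the Euclidean metric. For $B\geq0$ it is the fourth root of the real determinant.

For a real function $u$, put
$$Hu[\xi]=\sum_Q\nabla^2u(Q\xi,Q\xi),\qquad \delta_\xi u=(du(Q\xi))_Q\in\mathbb R^4 .$$
Then
$$H(\chi(u))[\xi]=\chi'(u)Hu[\xi]+\chi''(u)|\delta_\xi u|^2.$$
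We call $u$ *plurisubharmonic* (psh) if $Hu\ge0$. We regard $\mathbb H^n$ as a right vector space, so $Hu[\xi]$ at $q$ is the Laplacian of $a\mapsto u(q+\xi a)$ at $a=0$.

Under the correspondence between HKT forms and metrics, $\partial\partial_Ju$ corresponds to a fixed positive multiple of $Hu$. A hyperhermitian metric is HKT exactly when it is locally of the form $Hu$ [BaS, AV1]. After rescaling $\varphi$, equation (1) becomes
$$\det\nolimits_g(g+H\varphi)=e^{F+b},\qquad g+H\varphi>0. \tag{2}$$

**Lemma 2.1** ([AS, Sr]). *For a solution of (2), $\operatorname{osc}\varphi$ is bounded in terms of the HKT manifold and an upper bound for $F+b$.*

*Proof.* It matters that no lower bound is needed, so we recall the argument, which goes back to Błocki. Normalize $\sup\varphi=0$. Since $\operatorname{tr}_gH\varphi\ge-n$, we have $\|\varphi\|_{L^1}\le C$.

Take a unit coordinate ball centred at a minimum of $\varphi$. Put $v=\varphi+\epsilon|x|^2$, with $\epsilon$ small and fixed. Let $P$ be the part of the lower contact set of $v$ where $|Dv|<\epsilon/2$. The Alexandrov–Bakelman–Pucci inequality gives $\int_P\det_{\mathbb R}D^2v\ge c\,\epsilon^{4n}$. On $P$ we have $|D\varphi|\le3\epsilon$, and hence
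$$0\le D^2v\le\sum_QD^2v(Q\cdot,Q\cdot)\le H\varphi+C\epsilon g\le g+H\varphi.$$
So (2) bounds the measure of $P$ from below. Since $\varphi\le\inf\varphi+\epsilon$ on $P$, the $L^1$ bound finishes the proof. ∎

**Lemma 2.2.** *The form $g_\gamma:=Ht$ is positive definite, and $g_\gamma[\xi]\ge2|\delta_\xi t|^2$.*

*Proof.* Let $\gamma_1=1$ and $\gamma_2=\dots=\gamma_n=\gamma$. Suppose first that all $q_j\ne0$. Put
$$m_j=e^{-2\gamma_jt}|q_j|^2,\qquad x_j=\delta_\xi\log|q_j|,\qquad \bar\gamma=\sum m_j\gamma_j\in[1,\gamma].$$
Then $|x_j|=|\xi_j|/|q_j|$ and $H\log|q_j|\,[\xi]=2|x_j|^2$. Applying $\delta_\xi$ and $H$ to $\sum m_j=1$ gives
$$\sum m_jx_j=\bar\gamma\,\delta_\xi t,\qquad 
\bar\gamma\,Ht[\xi]=2\sum m_j\big(|x_j|^2+|x_j-\gamma_j\delta_\xi t|^2\big).$$
Hence $Ht[\xi]\ge\frac2\gamma\sum e^{-2\gamma_jt}|\xi_j|^2$. By Cauchy–Schwarz, also $Ht[\xi]\ge2\bar\gamma|\delta_\xi t|^2$. Both inequalities extend by continuity. ∎

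The next identity drives both directions of Theorem A.

**Lemma 2.3.** *Let $\alpha>0$ and $p=1+\alpha/2$. Let $G$ be a positive $C^2$ function on an open subset of $\mathbb H^k$, and put $\Psi(z,w)=|w|^\alpha G(z)^p$ for $w\in\mathbb H^m\setminus0$. For $(\xi,\zeta)\in\mathbb H^k\times\mathbb H^m$, let $\zeta_\perp$ be the component of $\zeta$ orthogonal to $w\mathbb H$. Then*
$$\frac{H\Psi[(\xi,\zeta)]}{\Psi}=p\,\frac{HG[\xi]}G+2\alpha p\,\Big|\delta_\zeta\log|w|+\tfrac12\delta_\xi\log G\Big|^2+4\alpha\frac{|\zeta_\perp|^2}{|w|^2}. \tag{3}$$
*In particular, if $k=1$, $m=n-1$ and $\Delta G\ge0$, then $\Psi$ is psh and*
$$\det H\Psi=c_{n,\alpha}\,\Psi^n\,|w|^{-2(n-1)}\,\frac{\Delta G}{G},\qquad c_{n,\alpha}>0. \tag{4}$$

*Proof.* Put $x=\delta_\zeta\log|w|$ and $y=\delta_\xi\log G$, so that $|x|=|\zeta-\zeta_\perp|/|w|$. From $H(|w|^2)[\zeta]=8|\zeta|^2$ we get
$$H\log|w|\,[\zeta]=2|x|^2+4|\zeta_\perp|^2/|w|^2.$$
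By the chain rule, the left side of (3) equals
$$2\alpha|x|^2+4\alpha\frac{|\zeta_\perp|^2}{|w|^2}+p\frac{HG[\xi]}G-p|y|^2+|\alpha x+py|^2 .$$
The terms in $x,y$ add up to $2\alpha p|x+y/2|^2$. For (4), use $HG[\xi]=|\xi|^2\Delta G$ and remove $y$ by a triangular substitution of determinant one. ∎

The function $\Psi$ is a variant of Pogorelov's ansatz. In the complex case, plurisubharmonicity of $|w|^\alpha G^p$ requires $\log G$ to be subharmonic. Here it suffices that $G$ be subharmonic, so $G$ may vanish on the boundary of a cone.

## 3. The obstruction

In this section $\gamma$ may also be negative. On $(\mathbb H\setminus0)\times\mathbb H^{n-1}$ consider the $A$-invariant objects
$$r=\frac{|w|}{|z|^\gamma},\qquad \theta=\arccos\frac{\operatorname{Re}z}{|z|},\qquad \hat g=\frac{|dz|^2}{|z|^2}+\frac{|dw|^2}{|z|^{2\gamma}} .$$
Fix $\theta_0\in(\pi/2,\pi)$ with
$$\Big|\frac{2\gamma}{\gamma_*}-1\Big|>\frac{\pi}{\theta_0}. \tag{5}$$
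This is possible precisely when $\gamma>\gamma_*$ or $\gamma<0$. The set
$$T_R=\{\theta\le\theta_0,\ r\le R\}$$
is compact modulo $A$.

**Proposition 3.1.** *Let $u$ be a $C^2$ psh function near $T_R$. Suppose that $u$ depends on $w$ only through $|w|$, and that $u\circ A-u$ is constant. Then*
$$\min_{\theta\le\theta_0,\ r=R}\big(u(z,w)-u(z,0)\big)\le C\,R^{2-2/n}\Big(\max_{T_R}\det\nolimits_{\hat g}Hu\Big)^{1/n}, \tag{6}$$
*where $C$ depends only on $n,\gamma,\theta_0$.*

*Proof.* Put $v(z,w)=u(z,w)-u(z,0)$. This function is $A$-invariant. It is nonnegative, because $a\mapsto u(z,wa)$ is radial and subharmonic. Since $v$ is $C^2$ and vanishes at $w=0$, we have $v=O(r^2)$.

We may assume that the minimum in (6) is positive. Rescaling $w$ and $u$, we may then assume that $R=1$ and that this minimum is $1$. We must find a point of $T_1$ where $\det_{\hat g}Hu\ge c(n,\gamma,\theta_0)>0$.

*Step 1: a family of barriers.* Put $p=1+\alpha/2$ and $d=\gamma\alpha/p$. As $\alpha\to2-2/n$, we have $d\to2\gamma/\gamma_*$. By (5) we can choose $0<\alpha<2-2/n$ and $\kappa$ with
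$$\pi/\theta_0<\kappa<\min(2,|d-1|).$$
Since $\pi<\kappa\theta_0<2\pi$, a positive multiple $\phi$ of $\sin(\kappa\theta)/\sin\theta$ satisfies $\phi(\theta_0)=-1$. It is smooth on $\{\theta<\pi\}\subset S^3$, positive at $\theta=0$, and satisfies $\Delta_{S^3}\phi=-(\kappa^2-1)\phi$.

For $\tau\in[0,1]$, put $X=\phi+\tau$ and $G=|z|^{-d}X$. Where $X>0$,
$$\Delta G=|z|^{-d-2}\Big(\big((d-1)^2-\kappa^2\big)X+(\kappa^2-1)\tau\Big)\ge c\,|z|^{-2}G .$$
By Lemma 2.3, the function $\Psi_\tau=|w|^\alpha G^p=r^\alpha X^p$ is psh where $X>0$ and $r>0$. There it satisfies
$$\det\nolimits_{\hat g}H\Psi_\tau\ge c\,r^{-\sigma}X^{np},\qquad \sigma:=2(n-1)-n\alpha>0. \tag{7}$$

*Step 2: a contact point.* Put $m=p+np\alpha/\sigma$. Choose $\eta>0$ with $\eta(1+\max_{\theta\le\theta_0}\phi)^p\le1$. The function
$$\eta\,\big(r^\alpha(\phi+\tau)_+^p-\tau^m\big)-v$$
is $A$-invariant, so it attains its maximum on $T_1\times[0,1]$. This maximum is positive: take $\tau=0$, $\theta=0$ and $r$ small, and use $\alpha<2$.

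At a maximum point we therefore have
$$r^\alpha X^p>\tau^m,\qquad X>0,\qquad r>0. \tag{8}$$
Also $\theta<\theta_0$, since $X\le0$ at $\theta_0$. And $r<1$, by the choice of $\eta$. So the point is interior to $T_1$, and $Hv\ge\eta H\Psi_\tau$ there. The function $(z,w)\mapsto u(z,0)$ is psh, whence
$$Hu\ge Hv\ge\eta H\Psi_\tau . \tag{9}$$

*Step 3: $X$ is not too small.* We claim that $X^{m-p}\ge c\,r^\alpha$ at this point. If $\tau=1$, then (8) gives $X\ge1$ and the claim is clear.

If $\tau<1$, the derivative in $\tau$ is nonpositive:
$$p\,r^\alpha X^{p-1}\le m\tau^{m-1}.$$
Multiplying by $\tau$ and using (8) gives $\tau\le mX/p$. Substituting this back gives $r^\alpha\le(m/p)^mX^{m-p}$, as claimed.

Raising the claim to the power $\sigma/\alpha$ gives $X^{np}\ge c\,r^\sigma$. Now (7) and (9) yield $\det_{\hat g}Hu\ge c$. ∎

## 4. Non-solvability

The group $Sp(n-1)$ acts on $w$ from the left. It preserves $I,J,K$ and $t$, commutes with $A$, and is transitive on spheres.

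**Proof of Theorem A for $\gamma>\gamma_*$.** Write $g=g_\gamma$. Choose $\theta_0$ as in (5) and $\lambda\in(-\cos\theta_0,1)$. Define
$$F_k=-\log\Big(1+\exp\big(k(\lambda+e^{-t}\operatorname{Re}z)\big)\Big),\qquad k\geq1.$$
These are negative, real-analytic, $Sp(n-1)$-invariant functions on $M_\gamma$. Since $e^{-t}|z|\le1$, they tend uniformly to $-\infty$ on $\{\theta\le\theta_0\}$. On a fixed neighbourhood of $(-1,0)$ they satisfy $F_k\geq-\log2$.

Suppose that $(\varphi,b)$ solves (2) for $F=F_k$. All constants below are independent of $k$.

The elliptic operator $\operatorname{tr}_gH$ has no zeroth-order term. So there is a smooth positive probability measure $\mu$ that annihilates its image. The arithmetic–geometric mean inequality gives
$$ne^{(F_k+b)/n}\le n+\operatorname{tr}_gH\varphi.$$
Integrating, we get $e^{b/n}\int e^{F_k/n}d\mu\le1$, and hence $b\le C$. Lemma 2.1 now gives $\operatorname{osc}\varphi\le C_0$.

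By the strong maximum principle, two solutions with the same $b$ and the same supremum coincide. Thus $\varphi$ is $Sp(n-1)$-invariant, and Proposition 3.1 applies to $u=t+\varphi$. Since $t(z,0)=\log|z|$ and $t\ge\gamma^{-1}\log|w|$,
$$u(z,w)-u(z,0)\ge\gamma^{-1}\log r-C_0 .$$
Fix $R=e^{\gamma(C_0+1)}$. The metrics $g$ and $\hat g$ are uniformly equivalent on $T_R$, so (6) gives
$$1\le C\max_{T_R}e^{F_k/n}.$$
This is false for large $k$. ∎

The example in the introduction uses $\theta_0=2\pi/3$ and $\lambda=3/4$.

**Proof of Theorem C.** Take $\gamma=-1/(n-1)$, and let
$$N=\big((\mathbb H\setminus0)\times\mathbb H^{n-1}\big)/\langle A\rangle.$$
Then $A\in SL(n,\mathbb H)$ and $\det\hat g=1$. Choose $\theta_0$ as in (5).

The function $G=|z|^{-\gamma}$ is strictly subharmonic. By Lemma 2.3 with $\alpha=2$, the function $r^2$ is strictly psh where $w\ne0$. At $w=0$ we have $H(r^2)[(\xi,\zeta)]=8G^2|\zeta|^2$. On $\{\theta<\pi\}$, the function $\psi(z)=(1+\cos\theta)^{-1}$ satisfies
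$$\Delta\psi=\frac{2+\cos\theta}{|z|^2(1+\cos\theta)^2}>0.$$
So $\varrho=r^2+\psi-c_0$ is strictly psh for any constant $c_0$.

For large $c_0$, the set $D=\{\varrho<0\}\Subset N$ is a connected domain containing the image of $T_2$. Moreover $d\varrho\ne0$ on $\partial D$. Thus $D$ is smooth and strictly pseudoconvex. Consider
$$\det Hu=f\ \text{ in }D,\qquad u=r^2\ \text{ on }\partial D .$$
For every sufficiently small constant $f>0$, the strictly psh function $\underline u=r^2+\varrho/c_0$ is a subsolution.

Let $u\in C^2(D)\cap C(\overline D)$ be a psh solution. By the comparison principle it is unique, hence radial in $w$. Comparison also gives $u\ge\underline u\ge r^2-1$. The subharmonic function $u(z,0)$ has boundary values zero, so $u(z,0)\le0$. Inequality (6) with $R=2$ gives $3\le Cf^{1/n}$, which is false for small $f$. ∎

## 5. Early singularities of the HKT–Ricci flow

We prove Theorem B. Let $\gamma>5$ and $g=g_\gamma$. After a constant rescaling of time, the flow reads $\partial_sg_s=H\log\det g_s$ in flat coordinates.

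Put $\Sigma=2+2(n-1)\gamma$. The function $f_0=\log\det g+\Sigma t$ is $A$-invariant. Integrating in time, a smooth flow starting at $g+H\varphi_0$ has the form
$$g_s=(1-\Sigma s)g+H\varphi_s,\qquad \dot\varphi_s=\log\det\nolimits_gg_s+f_0 . \tag{10}$$
The conjecture predicts existence for $0\le s<1/\Sigma$. For each small $\epsilon>0$, we construct $\varphi_0$ whose flow does not exist on $[0,\epsilon]$. Constants are independent of $\epsilon$. We set $r=\infty$ where $z=0$.

*Step 1: a singular potential.* Choose $\alpha<1/2$ slightly larger than $2/(\gamma-1)$. With $p=1+\alpha/2$, we then have $d=\gamma\alpha/p\in(2,3)$. The function
$$G=|z|^{-d}\,\frac{\sin((d-1)\theta)}{\sin\theta}$$
is positive and harmonic on the cone $\mathcal C=\{\theta<\pi/(d-1)\}$, and vanishes on its boundary in $\mathbb H\setminus0$. Since $d<2\gamma/\gamma_*$, we can choose $\theta_0\in(\pi/2,\pi/(d-1))$ satisfying (5).

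Choose a smooth function $\beta\ge0$ on $S^3$ that has mean $2$ and vanishes on $\mathcal C$. Solve $\Delta_{S^3}k=\beta-2$ with $k\ge1$. Then
$$U(z)=\log|z|+k(z/|z|)$$
is subharmonic on $\mathbb H\setminus0$ and harmonic on $\mathcal C$. There are $0<r_0<R_1$ such that $t<U$ for $r\le r_0$ and $t>U+1$ for $R_1\le r<\infty$.

Put $\Psi=\eta|w|^\alpha G^p$ for $z\in\mathcal C$, and $\Psi=0$ otherwise. Here $\eta>0$ is chosen so that $\Psi\le1$ for $r\le2R_1$. Define
$$u_*=\max(U+\Psi,\,t)\ \text{ for }r\le2R_1,\qquad u_*=t\ \text{ for }r\ge R_1.$$
Then $\varphi_*=u_*-t$ is continuous on $M_\gamma$ and locally Lipschitz away from $\{w=0\}$. For $r\le r_0$ we have $u_*=U+\Psi$.

We will use the following property.

> (∗) If $u$ is smooth and strictly psh, then $u-u_*$ has no local maximum in $\{r<r_0\}$.

There are three cases. If $z\notin\mathcal C$, then $u_*$ is constant in $w$. If $z\in\mathcal C$ and $w=0$, then $u_*(\cdot,0)$ is harmonic near $z$. If $z\in\mathcal C$ and $w\ne0$, then $u_*$ is smooth and $\det Hu_*=0$ by (4). In each case a local maximum would contradict $Hu>0$.

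*Step 2: smooth initial data.* Approximate $x_+$ uniformly on $\mathbb R$ by a smooth convex function $\chi$ that vanishes near $(-\infty,0]$ and satisfies $0\le\chi'\le1$. The function
$$t+\chi\big(U+\chi(\Psi)-t\big)\qquad(r\le 2R_1),$$
extended by $t$, is smooth and psh, and it approximates $u_*$ uniformly. Subtract $t$ and multiply by a constant slightly less than $1$. This gives an $Sp(n-1)$-invariant $\varphi_0\in C^\infty(M_\gamma)$ with
$$g+H\varphi_0>0,\qquad|\varphi_0-\varphi_*|\le\epsilon .$$
Suppose that (10) has a smooth solution on $[0,\epsilon]$. By uniqueness, it is $Sp(n-1)$-invariant.

*Step 3: the potential moves little.* Write $\ell=\log(1/\epsilon)$. We claim that
$$-C\epsilon\ell\le\varphi_\epsilon-\varphi_0\le n\epsilon\ell+C\epsilon. \tag{11}$$

Mollify $\varphi_*$ away from $\{w=0\}$ and add $\epsilon$ times a fixed smooth function. This gives a smooth $\psi$ on $\{r\ge r_0/2\}$ such that

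- $|\psi-\varphi_*|\le C\epsilon$ and $H\psi\le C\epsilon^{-1}g$;
- $\psi>\varphi_*$ on $\{r=r_0/2\}$;
- $\psi<\varphi_*$ on $\{r\ge r_0\}$.

Let $\bar\varphi$ equal $\varphi_*$ on $\{r\le r_0/2\}$ and $\min(\varphi_*,\psi)$ elsewhere. It is continuous, and $\bar\varphi\le\varphi_*$.

Let $x$ be a spatial maximum of $\varphi_s-\bar\varphi$. If $\bar\varphi(x)=\varphi_*(x)$, then $r(x)<r_0$ and $x$ also maximizes $\varphi_s-\varphi_*$. This contradicts (∗), because $H(t+\varphi_s)\ge g_s>0$. So $\bar\varphi=\psi$ near $x$. It follows that $g_s\le C\epsilon^{-1}g$ and $\dot\varphi_s\le n\ell+C$ at $x$. The maximum principle gives the upper bound in (11).

At a spatial minimum of $\varphi_s-(1-(\Sigma+1)\epsilon)\varphi_0$, the inequality $H\varphi_0\ge-g$ gives $g_s\ge\epsilon g$. Hence $\dot\varphi_s\ge-n\ell-C$ there. This gives the lower bound.

*Step 4: the volume form.* We use a standard quantity from the Kähler–Ricci flow; see [GZ]. With $L_s=\operatorname{tr}_{g_s}H$, equation (10) gives
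$$(\partial_s-L_s)\dot\varphi_s=-\Sigma\operatorname{tr}_{g_s}g,\qquad L_s\varphi_s=n-(1-\Sigma s)\operatorname{tr}_{g_s}g.$$
Therefore
$$(\partial_s-L_s)\big(s\dot\varphi_s-\varphi_s+\varphi_0-ns\big)=-\operatorname{tr}_{g_s}(g+H\varphi_0)<0 .$$
So $\epsilon\dot\varphi_\epsilon\le\varphi_\epsilon-\varphi_0+n\epsilon$. By (11), $\det_gg_\epsilon\le C\epsilon^{-n}$.

*Step 5: the contradiction.* Apply Proposition 3.1 to $u=(1-\Sigma\epsilon)t+\varphi_\epsilon$, with $R\le r_0$. On $\{\theta\le\theta_0\}$ we have $\Psi\ge c\,r^\alpha$. Using (11) and Step 4, we obtain
$$cR^\alpha-C\epsilon\ell\le CR^{2-2/n}\epsilon^{-1}.$$
Choose $R^\alpha=\epsilon\ell^2$. For small $\epsilon$ the left side exceeds $\epsilon$. The right side is $o(\epsilon)$, because $(2-2/n)/\alpha>2$. This contradiction proves Theorem B. ∎

## 6. A Laplacian estimate and the proof of Theorem D

### 6.1. Reduction to an upper bound

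Use the continuity method with data $sF$, $0\le s\le1$. Write $\tilde g=g+H\varphi$, and put
$$L=\operatorname{tr}_{\tilde g}H,\qquad \mathcal F=\operatorname{tr}_{\tilde g}g .$$
From now on, gradients of functions and their norms refer to $\tilde g$. Constants are uniform along the path, and we write $F$ for $sF$.

The maximum principle gives $|b|\le\sup|F|$. By Lemma 2.1 we may normalize $0\le\varphi\le C_0$. From (2),
$$L\varphi=n-\mathcal F,\qquad \mathcal F\ge c>0,\qquad\tilde g\le C\mathcal F^{n-1}g. \tag{12}$$

It suffices to prove $\tilde g\le Cg$. Indeed, $L$ has index zero, its kernel consists of constants, and its image contains no nonzero constant. This gives openness.

For closedness, the upper bound and (2) give $C^{-1}g\le\tilde g\le Cg$. Linear theory for $\operatorname{tr}_gH$ then bounds $\varphi$ in $C^{1,\beta}$ for each $\beta<1$. In a local $g$-orthonormal quaternionic frame, (2) becomes
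$$\inf_a\operatorname{tr}\big(a\,(g+H\varphi)\big)=ne^{(F+b)/n},$$
where $a$ ranges over a fixed compact set of positive hyperhermitian matrices of determinant one. This is a concave, uniformly elliptic equation for $D^2\varphi$ with Hölder coefficients. The Evans–Krylov–Caffarelli estimate [CC, Theorems 6.6 and 8.1] and Schauder theory bound all higher derivatives.

### 6.2. Two identities

**Lemma 6.1.** *Every HKT metric $\tilde g$ satisfies*
$$(\nabla_\eta\tilde g)[\xi]=\sum_Q(\nabla_{Q\xi}\tilde g)(Q\xi,\eta), \tag{13}$$
$$\sum_Q(\nabla^2_{Q\eta,Q\eta}\tilde g)[\xi]=\sum_Q(\nabla^2_{Q\xi,Q\xi}\tilde g)[\eta]. \tag{14}$$

*Proof.* The Obata curvature $\mathcal R$ commutes with $I,J,K$ and satisfies $\mathcal R(Q\cdot,Q\cdot)=\mathcal R$; see [So]. Let $X$ run over the four vectors $Q\xi$, and $Y$ over the four vectors $Q\eta$.

The map $I$ permutes the vectors $X$ up to sign, so $\sum_XX\otimes IX$ is antisymmetric. Also $\sum_X\mathcal R(X,IX)=0$: two terms equal $\mathcal R(\xi,I\xi)$, and the other two equal its negative. The same statements hold for $J$ and $K$. Summing the Bianchi identity for $(\eta,X,IX)$ over $X$ therefore gives $2I\sum_X\mathcal R(\eta,X)X=0$. Thus
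$$\sum_X\mathcal R(\eta,X)X=0. \tag{15}$$

Write $\tilde g=Hu$ locally, and $u_{XYZ}=(\nabla_X\nabla^2u)(Y,Z)$. By (15) and the Ricci identity,
$$\sum_Xu_{\eta XX}=\sum_Xu_{XX\eta}. \tag{16}$$
The right side of (13) is $\sum_Q\sum_Xu_{X,QX,Q\eta}$. For $Q\ne1$, antisymmetry turns the inner sum into $-\frac12du\big(\sum_X\mathcal R(X,QX)Q\eta\big)=0$. So (13) follows from (16).

Differentiate (16), writing the new derivative as the first index. Summing over $X$ and $Y$ gives
$$\sum u_{YYXX}=\sum u_{YXXY},\qquad \sum u_{XXYY}=\sum u_{XYXY}.$$
By the Ricci identity, the difference of the right sides is
$$-\sum\nabla^2u(\mathcal R(Y,X)X,Y)-\sum\nabla^2u(X,\mathcal R(Y,X)Y).$$
Both sums vanish by (15). This proves (14). ∎

### 6.3. The estimate

The next lemma extends the square-root estimate of Alesker [A], in the form used by Gentili–Vezzoni [GV2], to an arbitrary Obata connection.

**Lemma 6.2.** *Let $h$ be a hyperhermitian metric on $M$, and let $\Lambda>0$ satisfy*
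$$\sum_Q(\nabla^2_{Q\eta,Q\eta}h)[\xi]\le\Lambda\,g[\eta]\,h[\xi]\quad\text{for all }\xi,\eta. \tag{17}$$
*Let $\lambda$ be the largest eigenvalue of $\tilde g$ relative to $h$. Let $Y>0$ be a smooth function near a point $x$, with*
$$LY\le(C_1-2\Lambda\mathcal F)\,Y.$$
*If $\lambda/Y$ has a local maximum at $x$, then $\lambda(x)$ is bounded in terms of $h,\Lambda,C_1$ and the data.*

*Proof.* Choose an eigenvector $\xi$ for $\lambda(x)$ with $\tilde g[\xi]=1$. Extend it by parallel transport along the Obata geodesics from $x$. Put $W=\tilde g[\xi]$ and $k=h[\xi]$.

At $x$, regard $S_Q=\nabla_{Q\xi}\tilde g$ as a $\tilde g$-symmetric endomorphism. It commutes with $I,J,K$. Write $|S|^2=\frac14\operatorname{tr}_{\mathbb R}S^2$. Differentiate the logarithm of (2) twice along the four geodesics with directions $Q\xi$, add the results, and use (14). This gives
$$LW\ge\sum_Q|S_Q|^2-Cg[\xi].$$

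Write $S_Q\xi=s_Q\xi+y_Q$, where $s_Q\in\mathbb R$ and $y_Q$ is orthogonal to the quaternionic line of $\xi$. Then $|S_Q|^2\ge s_Q^2+2|y_Q|^2$. By (13), $\nabla W=\sum_Q(s_QQ\xi+Qy_Q)$. Hence
$$|\nabla W|^2\le\sum s_Q^2+4\sum|y_Q|^2\le2\sum|S_Q|^2 .$$
Since $W(x)=1$, we get $2L\sqrt W=LW-\frac12|\nabla W|^2\ge-Cg[\xi]$ at $x$.

A constant multiple of $\sqrt{kY}$ touches $\sqrt W$ from above at $x$. By concavity of the geometric mean and (17),
$$-Cg[\xi]\le\frac{2L\sqrt{kY}}{\sqrt{kY}}\le\frac{Lk}k+\frac{LY}Y\le C_1-\Lambda\mathcal F .$$
If $g[\xi]\ge1$, then $\lambda(x)=1/h[\xi]$ is bounded. Otherwise $\mathcal F(x)\le C$, and (12) bounds $\lambda(x)$. ∎

### 6.4. Proof of Theorem D

*Case 1.* Choose a smooth quaternionic splitting $TM=\bigoplus E_j$ of the flag. Let $h_j$ be the parallel metric on $E_j\cong V_j/V_{j-1}$. Then $\nabla=\nabla^0+B$, where $\nabla^0$ preserves each $(E_j,h_j)$ and $B$ maps $E_j$ into $V_{j-1}$.

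Put $h=\bigoplus\epsilon^{-2j}h_j$, so that $\nabla^0h=0$. The endomorphisms given by $B$ and by its first $\nabla^0$-derivatives are strictly triangular. Their $h$-operator norms are therefore $O(\epsilon)$, when directions of differentiation are measured by $g$. Differentiating $(\nabla_\eta h)[\xi]=-2h(B_\eta\xi,\xi)$ shows that (17) holds with $\Lambda=C\epsilon$.

Fix $\epsilon$ so small that (17) holds with $\Lambda=1/(2+2C_0)$. The function $Y=1+\varphi$ satisfies
$$LY=n-\mathcal F\le(n-2\Lambda\mathcal F)Y.$$
Lemma 6.2, applied at a global maximum of $\lambda/Y$, gives $\tilde g\le Cg$.

*Nilmanifolds.* An invariant hypercomplex structure on a nilmanifold that admits an HKT metric is abelian [BDV]. This means that $[QX,QY]=[X,Y]$ on the Lie algebra. So each term $\mathfrak z_j$ of the ascending central series is a quaternionic subspace.

Since $\nabla$ is torsion-free and preserves $I,J,K$, we have (see [So])
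$$2\nabla_XY=[X,Y]+I[IX,Y]-J[X,JY]+K[IX,JY].$$
Thus $\nabla_X\mathfrak z_j\subset\mathfrak z_{j-1}$ for invariant $X$. The $\mathfrak z_j$ define a parallel flag whose quotients have global parallel frames, and Case 1 applies.

*Case 2.* Choose vector fields $X_1,\dots,X_N$ that preserve $I,J,K$ and span $TM$. Let $X=\sum c_iX_i$, with constants satisfying $\sum c_i^2\le1$. The Lie derivative along $X$ commutes with $H$. Differentiating the logarithm of (2), and using concavity and $\mathcal F\ge c$, we get
$$|L(X\varphi)|\le C\mathcal F,\qquad L(XX\varphi)\ge-C\mathcal F .$$

We also have $Le^{-\varphi}=e^{-\varphi}(\mathcal F-n+|\nabla\varphi|^2)$. For a large constant $B$, it follows that $\mathcal F+|\nabla\varphi|^2\le C$ at a maximum of $X\varphi+Be^{-\varphi}$. By (12), $X\varphi\le C$ at that point, and hence everywhere. So $|d\varphi|_g\le C$.

Next, for $B$ large,
$$L\Big(XX\varphi+\sum_i(X_i\varphi)^2-B\varphi\Big)\ge\mathcal F+2\sum_i|\nabla X_i\varphi|^2-Bn .$$
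At a maximum of the function in parentheses, $\mathcal F$ and all $|\nabla X_i\varphi|$ are bounded. By (12), so is $XX\varphi$. Hence $XX\varphi\le C$ everywhere, uniformly in $X$. This gives $\nabla^2\varphi\le Cg$, and so $\tilde g\le Cg$. ∎

## 7. Solvability up to the threshold

Let $1\le\gamma\le\gamma_*$, $g=g_\gamma$ and $u=t+\varphi$, so that $\tilde g=Hu$. To complete Theorem A we prove $\tilde g\le Cg$.

Lemma 6.2 requires a function $Y$ that is small compared with $-LY/\mathcal F$. We obtain it by mollifying $u$, after proving an estimate for spherical means with an exponent above $2-2/n$.

**Step 1: a supersolution.** *There are uniform constants $\nu,\epsilon,c>0$ such that*
$$G=e^{-(2+\nu)t}\,(1-\epsilon e^{-9\varphi})$$
*satisfies $LG\le-cG$.*

Take $\nu\le1$ and $\epsilon\le1/2$. Put $d=2+\nu$ and
$$m=\frac{9\epsilon e^{-9\varphi}}{1-\epsilon e^{-9\varphi}}\in[\,9\epsilon e^{-9C_0},\,18\epsilon\,].$$
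We have $Lt=\mathcal F$, and Lemma 2.2 gives $|\nabla t|^2\le\mathcal F/2$. Therefore
$$\begin{aligned}\frac{LG}G&=-d\mathcal F+d^2|\nabla t|^2+m\big(n-\mathcal F-9|\nabla\varphi|^2-2d\langle\nabla t,\nabla\varphi\rangle\big)\\
&\le-2\big(\mathcal F-2|\nabla t|^2\big)+\tfrac32\nu\mathcal F+m\big(n-\tfrac12\mathcal F\big).\end{aligned}$$

The form $g[\xi]-2|\delta_\xi t|^2$ is nonnegative and has $g$-trace at least $n-1$. Where $\mathcal F\le4n$, (12) gives $\tilde g\le Cg$, so $\mathcal F-2|\nabla t|^2\ge c_1>0$. At such points $LG/G\le-c_1$, provided that $\epsilon$ and $\nu$ are small.

Where $\mathcal F\ge4n$, we have $LG/G\le(\frac32\nu-\frac14m)\mathcal F$. Choosing $\nu$ small after $\epsilon$ proves the assertion.

**Step 2: spherical means.** Since $\gamma\le\gamma_*$, we can fix $\alpha\in(2-2/n,2)$ with $\gamma\alpha/p\le2+\nu$, where $p=1+\alpha/2$.

Let $e_j$ be a standard basis vector of $\mathbb H^n$, with weight $\gamma_j\in\{1,\gamma\}$. Let $d\sigma$ be the invariant probability measure on the unit quaternions. Put
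$$S(q,a)=\int u(q+e_j\sigma a)\,d\sigma,\qquad a\in\mathbb H,\quad|a|\le\tfrac12e^{\gamma_jt(q)} .$$
*We claim that*
$$0\le S(q,a)-u(q)\le C\big(|a|\,e^{-\gamma_jt(q)}\big)^\alpha. \tag{18}$$

The lower bound is the sub-mean-value inequality. For the upper bound, put $d_j=\gamma_j\alpha/p$ and $G_j=G^{d_j/(2+\nu)}$. The exponent is at most $1$, so $LG_j\le-cG_j$.

The function $E(q,a)=|a|^\alpha G_j(q)^p$ is comparable to $(|a|e^{-\gamma_jt})^\alpha$. Both $E$ and $S-u$ are invariant under $(q,a)\mapsto(Aq,e^{\gamma_j}a)$. Their domain is compact modulo this map, and $|S-u|\le C$ on it.

For a large constant $B$, the function $S-u-BE$ is negative on the boundary of the domain. It vanishes where $a=0$. Suppose that it has a positive maximum. This is attained at an interior point $(q,a)$ with $a\ne0$, and we may assume $|t(q)|\le1$.

At $q$, write $-\frac12d\log G_j=\operatorname{Re}\ell_0$ with $\ell_0:\mathbb H^n\to\mathbb H$ right-linear. Put $\ell=a\ell_0$. On the vectors $(\xi,\ell\xi)$, the last two terms of (3) for $E$ vanish. The maximum condition therefore gives
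$$P[\xi]:=\int Hu(q+e_j\sigma a)\big[\xi+e_j\sigma\,\ell\xi\big]\,d\sigma\ \le\ Hu(q)[\xi]+BpE\,\frac{HG_j[\xi]}{G_j}.$$

Let $f=\log\det Hu=F+b+\log\det g$. Its $C^2$ norm is uniformly bounded on compact sets. By concavity of $\log\det$,
$$\log\det P\le f(q)+\operatorname{tr}_{\tilde g}(P-\tilde g)\le f(q)-cB|a|^\alpha .$$
The map $\xi\mapsto\xi+e_j\sigma\,\ell\xi$ has real determinant $|1+\sigma\ell(e_j)|^4$. By concavity again,
$$\log\det P\ge\int f(q+e_j\sigma a)\,d\sigma+2\int\log|1+\sigma\ell(e_j)|\,d\sigma\ge f(q)-C|a|^2 .$$
Here the second integral is nonnegative, because $\log|x|$ is subharmonic on $\mathbb R^4$.

Thus $cB\le C|a|^{2-\alpha}\le C$. This is impossible for large $B$, which proves (18).

**Step 3: mollification.** Let $u_\rho$ be obtained by convolving $u$, in each quaternionic variable, with a radial mollifier of small radius $\rho$. We work on a neighbourhood of $\{|t|\le1\}$. By (18),
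$$0\le u_\rho-u\le\omega:=C\rho^\alpha .$$

The Laplacian $\Delta_ju$ in the variable $q_j$ is nonnegative. Green's formula and (18) give
$$\int_{|a|<\rho}\Delta_ju(q+e_ja)\,da\le C\rho^2\big(S(q,2\rho)-S(q,\rho)\big)\le C\rho^{2+\alpha}.$$
Hence $0\le Hu_\rho\le C\rho^{\alpha-2}g$. Concavity of $\log\det$ gives $\det Hu_\rho\ge c$. Consequently
$$Hu_\rho\ge\mu g,\qquad\mu:=c\,\rho^{(2-\alpha)(n-1)}.$$
Because $\alpha>2-2/n$, the ratio $\mu/\omega$ tends to infinity as $\rho\to0$.

**Step 4: conclusion.** Fix $\Lambda$ such that (17) holds for $h=g$. On $\{|t|\le1\}$ put
$$Y=u-u_\rho+\omega(2+4t^2).$$
The last term is a localization in the manner of Richberg. We have $\omega\le Y\le6\omega$ and
$$LY\le n-(\mu-C\omega)\mathcal F.$$
Fix $\rho$, independently of the solution, so that $\mu\ge(C+12\Lambda)\omega$. Then
$$LY\le(n/\omega-2\Lambda\mathcal F)\,Y .$$

The eigenvalue $\lambda$ is $A$-invariant, so it attains its global maximum in $\{|t|\le1/2\}$, where $Y\le3\omega$. On $\{|t|=1\}$ we have $Y\ge5\omega$. Hence the maximum of $\lambda/Y$ over $\{|t|\le1\}$ occurs at an interior point $x$. Lemma 6.2 gives
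$$\max\lambda\le6\lambda(x)\le C.$$
This completes the proof of Theorem A. ∎
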